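# Deterministic Weighted Minimum Cut in O(m + n polylog n) Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm that finds an exact minimum cut of a weighted undirected graph in $O(m+n\log^{O(1)}n)$ time. This is linear, and hence optimal, once the average degree exceeds a fixed power of $\log n$. The best previous deterministic bound was $m\log^{O(1)}n$. We first construct a sparse approximation of the small cuts, without expander decompositions. We then find the exact optimum using the majority-candidate method that Gagie, He and Navarro developed for queries on tree paths.

## 1. Introduction

Let $G=(V,E,w)$ be an undirected graph with $n$ vertices, $m$ edges and positive weights. A *cut* is a nonempty proper subset $S\subset V$, identified with its complement. Its value $w(S)$ is the total weight of the edges leaving $S$. Let $\lambda$ be the minimum value of a cut.

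**Theorem 1.** There are an absolute constant $c$ and a deterministic algorithm that finds a minimum cut in $O(m+n\log^c n)$ time.

The model is the word RAM, with integer weights that fit in $O(1)$ words. The weights need not be polynomially bounded.

### Previous results

The main bounds for weighted graphs are as follows.

| Source | Time | Guarantee |
|---|---|---|
| Karger [16] | $O(m\log^3 n)$ | high probability |
| Gawrychowski, Mozes, Weimann [9, 10] | $O(m\log^2 n)$; $O(m\log n+n^{1+\varepsilon})$ | high probability |
| Gholami, Hajiaghayi, Mittal [11] (November 2026) | $O(m+n)$ | probability $2/3$ |
| The same, repeated | $O((m+n)\log n)$ | high probability |
| Li [19] | $m^{1+o(1)}$ | deterministic |
| Henzinger, Li, Rao, Wang [13] | $m\log^{O(1)}n$ | deterministic |
| **This paper** | $O(m+n\log^{O(1)}n)$ | **deterministic** |

Deterministic near-linear time was first achieved for simple unweighted graphs [17, 14]. The preprint [11] also announces deterministic linear time for unweighted multigraphs whose parallel edges are listed individually. Applied to integer weights, that result gives time proportional to the total weight.

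To our knowledge, no deterministic linear-time algorithm for weighted graphs was known at any density, even $m=\Theta(n^2)$. Nor was one known that succeeds with high probability. Theorem 1 settles both questions for all $m\ge n\log^c n$. Our constant $c$ is large, and we claim no improvement for sparser graphs.

### Approach

Call an unweighted multigraph $H$ on $V$, with cut function $h$, a *skeleton* if it has $n\log^{O(1)}n$ edges and, for some $\alpha>0$,

$$\big|\min(\alpha h(S),3\lambda)-\min(w(S),3\lambda)\big|\le \lambda/10\qquad\text{for every cut }S. \tag{1}$$

Theorem 1 follows from two new results.

**Theorem 2.** A skeleton can be constructed deterministically in $O(m+n\log^{O(1)}n)$ time.

**Theorem 3.** Given a skeleton, a minimum cut of $G$ can be found deterministically in $O(m+n\log^{O(1)}n)$ time.

As in Karger's algorithm, a skeleton yields polylogarithmically many trees, one of which crosses a minimum cut at most twice. Even reading $G$ once per tree would be too slow.

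We avoid this with the idea of Gagie, He and Navarro [8]. A label that fills more than a $\tau$ fraction of a prefix fills more than a $\tau/2$ fraction of the next prefix of power-of-two length. A few candidates therefore serve all prefixes, and they can be checked exactly with prefix counts.

In our setting, the two tree edges of a near-minimum cut satisfy a majority condition of the kind observed by Mukhopadhyay and Nanongkai [21]. Doubling prefixes give $O(\log n)$ candidate directions for an *entire tree path*. All candidate cuts can then be visited by moving only $n\log^{O(1)}n$ vertices from one side to the other. Each move is evaluated with prefix sums that are built once and shared by all trees.

Theorem 2 needs other ideas. Section 3 finds a vertex order in which every small cut consists of few intervals. Section 4 uses that order to halve an edge set in linear time. Section 5 proves Theorem 3 and does not depend on Sections 3 and 4.

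## 2. Tools

We may assume that $G$ is connected, that parallel edges have been merged, and that $n$ exceeds a suitable constant. The notation $\tilde O$ hides a power of $\log n$ with an absolute exponent. We write $w(X,Y)$ for the weight between $X$ and $Y$.

Besides textbook data structures, we use the following deterministic results.

* A maximum spanning tree can be found in $O(m+n\log n)$ time [6].
* A minimum spanning forest can be maintained under edge insertions and deletions in $O(\log^4 n)$ amortized time per update [15].
* An Euler tour of a tree can be stored in a balanced search tree so that an edge swap takes $O(1)$ splits and concatenations [12].
* For an unweighted multigraph with $M$ edges and minimum cut $L\ge1$, one can compute $L$, and $L$ spanning trees that together use each edge at most twice, in $\tilde O(LM)$ time ([7]; see [16, §4.1]).

We also use top trees [1], as stated in Section 5.

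### Orders

A *run* of $S$ in a linear order is a maximal interval lying on one side of $S$. An *Euler order* of a tree lists its vertices according to one chosen occurrence of each on an Euler tour.

Suppose $a$ tree edges cross $S$. The tour uses each edge twice, so $S$ separates at most $2a$ cyclically consecutive pairs of an Euler order and has at most $2a+1$ runs. This remains true when the order is restricted to a subset.

A *rectangle* is a product $I\times J$ of two dyadic intervals of an order. There are $O(n^2)$ rectangles, and each ordered pair of vertices lies in $O(\log^2 n)$ of them. If $S$ has at most $F$ runs, the ordered pairs separated by $S$ form a disjoint union of $O(F^2\log^2 n)$ rectangles.

### Truncation

Consider a loopless weighted multigraph with $N$ vertices and $M$ edges. A *maximum adjacency order* $v_1,\dots,v_N$ repeatedly scans a vertex with the largest weight to the vertices already scanned. It can be computed in $O(M+N\log N)$ time, or in $O(M+N)$ time for unit weights [22].

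Each vertex lists its edges to earlier vertices in scanning order. To *truncate at $k$*, keep only the first $k$ units of weight in each list. The resulting weights $w_k$ total at most $k(N-1)$.

The next lemma is a form of the certificate property in [22, 5].

**Lemma 4.** Let $(A,Z,B)$ partition the vertices, and let the weight between any two vertices be at most $\mu$. If truncation reduces the weight of some $A$–$B$ edge, then $w_k(A,B)\ge k-\mu|Z|$. In particular, $\min(w_k(S),k)=\min(w(S),k)$ for every cut $S$.

*Proof.* Let $V_i=\{v_1,\dots,v_i\}$. For $x\notin V_i$, put
$$r_i(x)=w_k(x,V_i)=\min(k,w(x,V_i)).$$
Thus $v_{i+1}$ maximizes $r_i$. Let $\beta_i$ be $\mu|Z\cap V_i|$ plus the $w_k$-weight of the $A$–$B$ edges that touch $V_i$.

We show by induction that $\min(r_i(x),r_i(y))\le\beta_i$ for all unscanned $x\in A$ and $y\in B$. This is clear for $i=0$. If $v_i\in Z$, both values grow by at most $\mu$.

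If $v_i\in A$, every unscanned $y\in B$ satisfies
$$r_{i-1}(y)=\min(r_{i-1}(v_i),r_{i-1}(y))\le\beta_{i-1}.$$
Adding $w_k(v_i,y)$ gives the stronger conclusion $r_i(y)\le\beta_i$. The case $v_i\in B$ is symmetric.

If an $A$–$B$ edge from $v_i$ to a later vertex $y$ is reduced, then $k=r_i(y)\le\beta_i\le\mu|Z|+w_k(A,B)$. ∎

### Deterministic selection

Suppose that each of at most $n$ items $v$ has a random nonnegative vector $X_v$, indexed by $O(n^3)$ coordinates $c$. Assume that always $X_{v,c}\le \mathbb E X_{v,c}+2$. Put $E_c=\sum_v\mathbb E X_{v,c}$, and let $z_c$ be a power of two in $[4(1+E_c),16(1+E_c)]$.

Process the items in turn. Let $\ell_c$ be the sum in coordinate $c$ of the outcomes chosen so far. Give coordinate $c$ the *price* $y_c=2^{\lfloor \ell_c/z_c\rfloor}/z_c$. For the next item $v$, choose an outcome minimizing $\sum_c y_cX_{v,c}$. This is the standard exponential-potential rule; compare [2].

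**Lemma 5.** At the end, $\ell_c=O((1+E_c)\log n)$ for every $c$.

*Proof.* Let $\Phi=\sum_c2^{\ell_c/z_c}$. We have $X_{v,c}\le z_c$, and $2^x-1\le x$ on $[0,1]$. So an item increases $\Phi$ by at most twice the price of its chosen outcome, and hence by at most $2\sum_c y_c\mathbb E X_{v,c}$. Prices never decrease, so
$$\Phi_{\rm end}-\Phi_{\rm start}\le 2\sum_c y_c^{\rm end}E_c\le\Phi_{\rm end}/2.$$
Thus $\Phi_{\rm end}\le2\Phi_{\rm start}=O(n^3)$. ∎

In our applications $E_c\le n^2$. Prices are then powers of two between $n^{-O(1)}$ and $n^{O(1)}$, and arithmetic on them is exact. To choose $z_c$, it suffices to round each $\mathbb E X_{v,c}$ up to a multiple of $1/n$. We store only the coordinates with $E_c>0$, in a balanced search tree.

## 3. An order in which small cuts have few runs

Let $\rho\ge\log n$ be a polylogarithmic power of two, to be fixed at the end of Section 4. Put $m_0=m/\rho+n$. In Sections 3 and 4, **the exponents hidden by $\tilde O$ and by $\rho^{O(1)}$ do not depend on the choice of $\rho$.**

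### 3.1 Rounding

Let $b$ be the smallest weight in a maximum spanning tree, so that $b\le\lambda\le mb$. Put $u=b/(100m)$. Define $g(e)$ by computing $\lfloor\min(w(e),3mb)/u\rfloor$ and setting all but its eight leading bits to zero. Discard edges of weight zero. Call the resulting graph $G'$, and let $\gamma$ be its minimum cut value.

Capping the weights does not affect $\min(w(S),3\lambda)$. The floors lose at most $mu\le\lambda/100$ per cut. Dropping bits loses at most a $2^{-7}$ fraction. Therefore

$$0\le\min(w(S),3\lambda)-\min(u\,g(S),3\lambda)\le\lambda/25. \tag{2}$$

In particular, $0.96\lambda\le u\gamma\le\lambda$ and $\gamma\ge96m$. All weights of $G'$ are integers at most $300m^2$.

### 3.2 A smaller, well-connected subgraph

**Lemma 6.** In $O(m)+\tilde O(m_0)$ time we can find a power of two $\kappa\ge\gamma/(16\rho)$ and a spanning subgraph $G_0$ of $G'$, with $\tilde O(m_0)$ edges, in which every cut has value at least $\kappa$.

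*Proof.* We use contractions in the style of Matula [20], inserting the edges from heavy to light. We maintain a partition of $V$ into $N$ classes. Initially the classes are singletons, $G_0$ has no edges, and $\kappa$ is the least power of two that is at least the total weight.

A *pass* does the following.

1. Contract the classes in the graph of inserted edges, and discard loops permanently.
2. Truncate this graph at $\kappa$.
3. Add to $G_0$, at full weight, every edge whose truncated weight is positive.
4. Merge the classes at the two ends of every edge whose weight was reduced.

By Lemma 4, passes preserve the invariant that *every cut splitting a class has value at least $\kappa$ in $G_0$*. Decreasing $\kappa$ also preserves it.

After a pass, all inserted edges between different classes belong to $G_0$. Their total weight is at most $\kappa$ times the previous number of classes. To *settle*, perform passes until one of them leaves at least half as many classes as it started with. The inserted edges between classes then weigh at most $2\kappa N$.

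Let $\omega$ run down through the powers of two, from the largest one not exceeding the maximum weight to $1$. Finally let $\omega=0$. For each value, do the following.

* While $N>1$ and $\kappa N>m\omega/\rho$, halve $\kappa$ and settle.
* Insert the edges with weights in $[\omega,2\omega)$ and settle.

Just before a halving, the uninserted edges weigh at most $2m\omega\le2\rho\kappa N$. Summing the cut values of the classes gives
$$\gamma N\le 4\kappa N+4\rho\kappa N\le8\rho\kappa N.$$
So $\kappa\ge\gamma/(16\rho)$ holds throughout, and there are $O(\log n)$ halvings. The stage $\omega=0$ ends with $N=1$, so the invariant gives the required connectivity.

There are $O(\log n)$ passes in total, since every pass either ends a settling or halves $N$. Only the first pass after an insertion adds new edges to $G_0$. It adds none if $N=1$, and otherwise at most $N(\kappa/\omega+1)\le m_0$. Each pass handles only edges of $G_0$ and newly inserted edges, which gives the time bound. ∎

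Set $\Lambda=64\rho\kappa$. Then $\kappa\le\gamma$ and $\Lambda\ge4\gamma$. Call a cut *small* if $g(S)\le\Lambda$.

### 3.3 Trees and layers

The next lemma follows the implicit tree-packing method of Chekuri and Quanrud [4].

**Lemma 7.** In $\tilde O(m_0)$ time we can construct spanning trees $T_1,\dots,T_\kappa$, represented by $\tilde O(m_0)$ edge swaps, that cross each small cut $O(\rho\log n)$ times on average.

*Proof.* Let $x_e$ be the number of trees chosen so far that contain $e$, divided by $g(e)$. Choose the next tree $T$ to be a minimum spanning tree of $G_0$ for the costs $2^{\lfloor x_e\rfloor}$. Put $\Phi=\sum_e g(e)2^{x_e}$.

Suppose the edges of cost at most $z$ form $p\ge2$ components. Then $T$ has $p-1$ edges of cost above $z$, while all edges of cost above $z$ together weigh at least $p\kappa/2$. Integrating over $z$ gives $\operatorname{cost}(T)\le2\Phi/\kappa$.

Adding $T$ therefore increases $\Phi$ by at most $\sum_{e\in T}2^{x_e}\le4\Phi/\kappa$. Over all $\kappa$ trees, $\Phi$ grows by at most a constant factor, so $x_e=O(\log n)$ for every $e$. The average crossing number of a small cut is thus $O(\Lambda\log n/\kappa)=O(\rho\log n)$.

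Each cost changes $O(\log n)$ times, and each change causes at most one swap. Maintain the tree dynamically, and use a priority queue to jump from one cost change to the next. ∎

**Lemma 8.** In $\tilde O(m_0)$ time we can find:

* sets $\{r\}=U_0\subset U_1\subset\dots\subset U_q=V$, with $q=O(\log n)$;
* for each $v\in U_i\setminus U_{i-1}$, a probability distribution $\mu_v$ on $U_{i-1}$.

The supports have total size $\tilde O(m_0)$. For a small cut $S$, let $\beta_v$ be the $\mu_v$-probability of the side of $S$ not containing $v$. Then $\sum_v\beta_v\le R$, where $R=\Theta(\rho\log^2 n)$.

*Proof.* Start with $U=V$ and remove one layer at a time. While $|U|\ge2$, replay the swaps of Lemma 7 while maintaining an Euler order. Let $p(v,v')$ be the fraction of the trees for which $v'$ follows $v$ cyclically in the order restricted to $U$.

A swap changes $O(1)$ of these successors. They can be found in $O(\log n)$ time by marking $U$ in the search tree. Thus $p$ has support $\tilde O(m_0)$ and is computed in that time. The pairs separated by a small cut have total $p$-weight $O(\rho\log n)$.

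The total $p$-weight is $|U|$, and there are no loops. A uniformly random $X\subseteq U$ has expected outgoing weight $|U|/4$. By conditional expectations, find in linear time an $X$ with $p(X,U\setminus X)\ge|U|/4$.

At least $|U|/8$ vertices $v\in X$ satisfy $p(v,U\setminus X)\ge1/8$. Remove these vertices as a layer. For each of them, let $\mu_v$ be $p(v,\cdot)$ conditioned on $U\setminus X$. Conditioning multiplies probabilities by at most $8$, so each of the $O(\log n)$ layers contributes $O(\rho\log n)$ to $\sum_v\beta_v$. ∎

A related terminal-halving step appears in Lee's work on cut queries [18]. Derandomizing through a small family of canonical vertex sets, as we do next, is also the strategy of Li [19], who obtains that family from expander decompositions.

### 3.4 Constructing the order

**Lemma 9.** In $\tilde O(m_0)+n\rho^{O(1)}$ time we can find an order of $V$ in which every small cut has at most $F=\rho^{O(1)}$ runs.

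*Proof.* For constants $c_1,c_2$ chosen below, put
$$D=\lceil c_1R\log^3n\rceil,\qquad F=\lceil c_2D^2\log^3n\rceil.$$
Let $t$ be the least power of two that is at least $F^2\log^2n$. Since $n$ is large, $4F\le t\le n$.

We process the layers $i=1,\dots,q$. For each $v\in U_i\setminus U_{i-1}$ we construct a list of vertices $a_v(j)\in U_{i-1}$, indexed by $j\in\mathbb Z_t$. We then construct an order $\pi_i$ of $U_i$.

For a small cut $S$, let $B_v$ be the set of $j$ for which $S$ separates $v$ from $a_v(j)$. We maintain two properties for every small $S$:

* **(a)** $\sum_{v\in U_i\setminus U_{i-1}}|B_v|\le tD/q$.
* **(b)** $S$ has at most $F$ runs in $\pi_i$.

Property (b) is trivial for $i=0$.

**Choosing the lists.** Partition the circle $[0,1)$ into consecutive half-open intervals of lengths $\mu_v(x)$, in the order $\pi_{i-1}$. Let $Q_v$ map each point to the vertex that owns its interval. For $\theta$ uniform in $[0,1/t)$, consider the list
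$$a_v(j)=Q_v(\theta+j/t).$$
Its *chords of step $s$*, for $s\in\{1,2,4,\dots,t/2\}$, are the $t$ ordered pairs $(a_v(j),a_v(j+s))$.

Introduce one coordinate for each step $s$ and each rectangle of $\pi_{i-1}$. Let $X_v$ count the chords of that step in that rectangle. This is the number of points of a shifted regular grid in the intersection of two circular arcs. The intersection consists of at most two arcs, so the count is always within $2$ of its mean. Use Lemma 5 to choose an offset $\theta$ for each $v$ in the layer.

**Proof of (a).** For each $v$ and $s$, the expected number of chords separated by $S$ is at most $2t\beta_v$. By (b) for $i-1$, the separated pairs form $O(F^2\log^2n)$ disjoint rectangles. Lemma 5 therefore bounds the number of separated chords, over the layer and over all steps, by

$$O\big(\log n\cdot\log t\cdot(tR+F^2\log^2n)\big)=O(tR\log^2n). \tag{3}$$

At most $4R$ vertices have $\beta_v>1/4$. They contribute at most $4Rt$ to (a).

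For any other $v$, the preimage under $Q_v$ of the opposite side consists of at most $F$ arcs. Hence $|B_v|\le t\beta_v+F\le t/2$. The mean of $|B_v\triangle(B_v+z)|$ over $z\in\mathbb Z_t$ is then
$$2|B_v|(1-|B_v|/t)\ge|B_v|.$$
Take a $z$ attaining at least the mean, write it in binary, and apply the triangle inequality. This gives
$$|B_v|\le\sum_{s\in\{1,2,4,\dots,t/2\}}|B_v\triangle(B_v+s)|.$$
The right side is exactly the number of separated chords of $v$.

By (3), the sum in (a) is $O(tR\log^2n)$, with a constant independent of $c_1$ and $c_2$. A sufficiently large $c_1$ gives (a).

**Time to choose the lists.** Here we must avoid paying a factor $t$ per support element. Let $d_v$ be the support size of $\mu_v$. For each step $s$, the map
$$x\mapsto(Q_v(x),Q_v(x+s/t))$$
has $O(d_v)$ constant pieces. Their endpoints are rationals with a common denominator of $O(\log n)$ bits. The pieces give all nonzero expectations $\mathbb E X_{v,c}$ in $\tilde O(d_v)$ time.

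Let $f(x)$ be the total price, over all steps, of the coordinates containing these pairs. The function $f$ has $O(d_v\log t)$ pieces, and the price of offset $\theta$ is $\sum_j f(\theta+j/t)$.

Compute this sum at $\theta=0$ by counting the grid points in each piece. As $\theta$ sweeps $[0,1/t)$, each breakpoint of $f$ is crossed by at most one grid point. Sorting the breakpoints modulo $1/t$ therefore finds the best offset in $\tilde O(d_v)$ time. Writing out the chosen list takes another $\tilde O(t)$ time.

**Choosing the order.** For each $j$, the edges $\{v,a_v(j)\}$ with $v\in U_i\setminus\{r\}$ form a tree on $U_i$, because each points to an earlier layer. Compute an Euler order of each of these $t$ trees. By (a), every small cut crosses one of the trees at most $D$ times, so it has at most $2D+1$ runs in one of the orders.

Apply Lemma 5 again. This time item $v$ chooses a parent $a_v(j)$ with $j$ uniform. The coordinates are the rectangles of all $t$ orders, and $X_v$ indicates those containing $(v,a_v(j))$. This takes $\tilde O(nt^2)$ time and produces a single tree.

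For a small cut, the expected number of separated parent pairs is at most $D$. In one of the orders, the separated pairs form $O(D^2\log^2n)$ disjoint rectangles. So the chosen tree crosses the cut $O(D^2\log^3n)$ times. Let $\pi_i$ be its Euler order. A sufficiently large $c_2$ gives (b).

The order $\pi_q$ proves the lemma. ∎

## 4. From the order to a skeleton

For a multiset $J$ of unit edges, let $J(S)$ be the number of its edges that cross $S$.

**Lemma 10 (halving).** Let $J$ consist of $M$ unit edges on an ordered vertex set, and let $k,F$ be positive integers. In $O(M+n)$ time we can partition $J$ into $K,J_+,J_-$ with $|K|\le M/4$ and $|J_+|\le|J_-|$, so that $J'=K+2J_+$ satisfies
$$|\min(J'(S),k)-\min(J(S),k)|=O(F^2\sqrt k)$$
for every cut $S$ with at most $F$ runs.

*Proof.* Sort the $2M$ edge endpoints by vertex and give them distinct positions. A cut with at most $F$ runs on the vertices has at most $F$ runs on the positions.

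**Edges to keep.** Divide the positions into consecutive *groups* of length $16k$, the last possibly shorter. Call two distinct groups a *heavy pair* if more than $k/F$ edges join them. Form the multigraph on the groups, omitting loops and all edges of heavy pairs. Truncate it at $2k$, and let $K$ be the surviving edges. There are at most $1+M/(8k)$ groups, so $|K|\le M/4$.

**Signing the other edges.** Also divide the positions into consecutive *segments* of length $\lceil\sqrt k\rceil$. Each segment has two lists of edges of $J\setminus K$:

* those whose left end is in the segment, sorted by right end;
* those whose right end is in the segment, sorted by left end.

Pair consecutive edges in each list, leaving at most one unpaired. The pairs form two matchings on $J\setminus K$, and the union of two matchings is bipartite. We can therefore give paired edges opposite signs. Let $J_+$ be the smaller sign class. With radix sort, all these steps take linear time.

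Let $X$ be an interval inside one group, and let $Y$ be an interval disjoint from $X$. Then

$$\text{the signs of the edges of }J\setminus K\text{ between }X\text{ and }Y\text{ sum to }O(\sqrt k)\text{ in absolute value.} \tag{4}$$

Indeed, $X$ consists of $O(\sqrt k)$ whole segments and $O(\sqrt k)$ other positions. The edges from a whole segment to $Y$ are consecutive in one of its lists, so they contribute at most $2$. Each other position contributes at most $1$.

**The error.** Fix $S$. At most $F$ groups are *mixed*, meaning that they meet both sides of $S$.

Suppose that some edge outside $K$ joins two unmixed groups that lie on opposite sides and are not a heavy pair. Apply Lemma 4 with $Z$ the set of mixed groups and $\mu=k/F$. It gives $K(S)\ge 2k-k=k$. Both minima in the statement then equal $k$.

Otherwise, every crossing edge outside $K$ is of one of two kinds.

1. It touches a mixed group. Cut the positions at the ends of all runs and all mixed groups, obtaining $O(F)$ intervals. The edges of this kind split into $O(F^2)$ sets of the form (4).
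2. It belongs to a heavy pair of unmixed groups on opposite sides. There are at most $F\,J(S)/k$ such pairs, and (4) applies to each.

Thus, for an absolute constant $C$,
$$|J'(S)-J(S)|\le CF^2\sqrt k+CF\,J(S)/\sqrt k.$$
This proves the claim when $J(S)\le k$. If $J(S)>k$ and $CF\le\sqrt k$, it gives $J'(S)\ge k-2CF^2\sqrt k$, as required. If $CF>\sqrt k$, the claim is trivial because the error is at most $k$. ∎

### Proof of Theorem 2

Take the order and the bound $F$ from Lemma 9. Let $\delta$ be the largest power of two that is at most $\kappa/(100F)$. Add to $G'$ a path that follows the order, with weight $\delta$ on each edge.

The path increases each small cut by at most $\kappa/100$. It therefore changes $\min(g(S),\Lambda)$ by at most $\kappa/100$ for *every* cut.

We leave the path untouched during the halvings below. It alone gives value at least $\Lambda$ to every cut with more than $F'=\Lambda/\delta=\rho^{O(1)}$ runs. So we only need to control cuts with at most $F'$ runs.

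Split each edge of $G'$ into at most eight edges whose weights are powers of two. Let $\eta\le\delta$ be a power of two, chosen below. For $\omega=1,2,4,\dots,\eta/2$, repeat the following while edges of weight $\omega$ remain:

> Apply Lemma 10 to these edges, with parameters $k=\Lambda/\omega$ and $F'$. Keep $K$ at weight $\omega$, give $J_+$ weight $2\omega$, and delete $J_-$.

For a fixed $\omega$, the input shrinks by a factor of at least four per call, so there are $O(\log n)$ calls. At most half of the edges of weight $\omega$ pass to weight $2\omega$. The total time is therefore $O(m+n\log^2n)$.

One call changes a cut value, capped at $\Lambda$, by $O(F'^2\sqrt{\Lambda\omega})$. The other edges do not affect this bound, because for $y\ge0$,
$$\min(x+y,\Lambda)=\min(\min(x,\Lambda)+y,\Lambda).$$
The total error is $O(F'^2\sqrt{\Lambda\eta}\log n)$. This is at most $\kappa/100$ for a suitable $\eta=\kappa/\rho^{O(1)}$. Since $\kappa\ge6m/\rho$ and $n$ is large, we have $\eta\ge1$.

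All weights are now multiples of $\eta$. Truncate the whole graph at $\Lambda$. By Lemma 4, this preserves cut values capped at $\Lambda$. Replace each weight $j\eta$ by $j$ unit edges. The resulting graph $H$ has at most $n\Lambda/\eta=n\rho^{O(1)}$ edges, and
$$|\min(\eta h(S),\Lambda)-\min(g(S),\Lambda)|\le\kappa/50.$$
We have $u\kappa\le\lambda$ and $u\Lambda\ge3\lambda$. Combining this estimate with (2) proves (1) for $\alpha=u\eta$.

The total time is $O(m+(m/\rho)\log^{c_0}n)+n\rho^{O(1)}$ for an absolute constant $c_0\ge1$. Take $\rho$ to be the least power of two that is at least $\log^{c_0}n$. ∎

## 5. Exact search using majority candidates

Let $H$ be a skeleton and let $L$ be its minimum cut value. Since $L$ is at most the average degree of $H$, we have $L=\tilde O(1)$. By (1), $0.9\lambda\le\alpha L\le1.1\lambda$.

Call a cut *tight* if $h(S)\le5L/4$, and *light* if $h(S)\le2L$. Two properties follow from (1).

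* **(P1)** Every minimum cut of $G$ is tight. Indeed, it has $\alpha h(S)\le1.1\lambda\le5\alpha L/4$.
* **(P2)** If $S$ is tight and $w(S')\le w(S)$, then $S'$ is light. Indeed, $w(S)\le1.475\lambda$, so $\alpha h(S')\le1.575\lambda\le2\alpha L$.

Compute Gabow's $L$ spanning trees of $H$. A tight cut crosses them at most $5/2$ times on average, so it crosses one of them at most twice.

Let $\sigma$ be an Euler order of any spanning tree of $H$. Every light cut has at most $4L+1$ runs in $\sigma$. Radix-sort all adjacency lists of $G$ by $\sigma$, and store their prefix sums using the original weights.

**This is the only step of this section that scans the edges of $G$.** Afterwards, given the runs of a light cut $S$, we can compute $w(v,S)$ for any vertex $v$ in $\tilde O(1)$ time by binary search.

Now fix one of the trees, $T$. Let $S_e$ be the cut that crosses only the tree edge $e$. For $e\ne f$, let $S_{ef}=S_e\triangle S_f$. We call all these cuts *$T$-cuts*. We will find, in $\tilde O(n)$ time, a light cut that is at least as good in $G$ as every tight $T$-cut, provided a tight $T$-cut exists.

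### 5.1 Comparing nearby cuts

Define $d(S,S')=\min(|S\triangle S'|,\,n-|S\triangle S'|)$. This is a metric on sets modulo complementation.

**Lemma 11.** After $\tilde O(n)$ preprocessing for $T$, the following can be done for any sequence $S_1,\dots,S_k$ of $T$-cuts. We can find the first light member that minimizes $w$ among the light members, or report that none is light, in time
$$\tilde O\Big(k+\sum_i d(S_i,S_{i+1})\Big).$$

*Proof.* A $T$-cut consists of $O(1)$ intervals in a preorder of $T$. In these preorder coordinates, build two-dimensional range trees [3] for the edges of $H$ and for the consecutive pairs of $\sigma$. The first gives $h(S)$ in $\tilde O(1)$ time. The second lists the run boundaries in $\sigma$ of a light cut in $\tilde O(1)$ time.

Delete the members that are not light. By the triangle inequality, this does not increase the sum of distances.

For consecutive survivors $S,S'$, choose sides so that $|S\triangle S'|=d(S,S')$. Put $\varphi(v)=w(v,V)-w(v,S)-w(v,S')$. Then
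$$w(S')-w(S)=\sum_{v\in S'\setminus S}\varphi(v)-\sum_{v\in S\setminus S'}\varphi(v).$$
This follows from $w(S)=\mathbf 1^{\mathsf T}Wx-x^{\mathsf T}Wx$, where $W$ is the symmetric weight matrix and $x$ is the indicator vector of $S$.

The vertices of $S\triangle S'$ can be listed from the preorder intervals, and each term costs $\tilde O(1)$. Accumulating these differences compares all the survivors exactly. ∎

### 5.2 Searching a pair of paths

A *block* is a pair $(P,Q)$ of nonempty, edge-disjoint subpaths of one path in $T$. Its cuts are the $S_{ef}$ with $e\in P$ and $f\in Q$.

Let $X_e$ be the side of $e$ away from $Q$, and let $Y_f$ be the side of $f$ away from $P$. These sets are disjoint, and $S_{ef}=X_e\cup Y_f$. The sets $X_e$ form a strictly increasing chain, as do the sets $Y_f$. Define the *span* of the block as
$$1+|X_{\max}\setminus X_{\min}|+|Y_{\max}\setminus Y_{\min}|.$$

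**Lemma 12.** In $\tilde O(\mathrm{span})$ time we can either report that a block has no tight cut, or find a light cut of the block that is at least as good in $G$ as all its tight cuts.

*Proof.* Index rows and columns by the two increasing chains. The matrix with entries
$$w(S_{ef})=w(X_e)+w(Y_f)-2w(X_e,Y_f)$$
is Monge, as in [21]. Indeed, for $X\subseteq X'$ and $Y\subseteq Y'$,
$$w(X,Y)+w(X',Y')-w(X,Y')-w(X',Y)=w(X'\setminus X,Y'\setminus Y)\ge0.$$
So the columns of the leftmost row minima are nondecreasing. The same holds for $h$.

Row minima can be found by the usual recursion: scan the middle row, split the column range at its leftmost minimum, and recurse on both halves. There are $O(\log n)$ levels. Within one level, the column ranges overlap only at their ends.

First run this recursion for $h$, and delete every row that has no tight entry. By (P2), every $w$-minimum of a remaining row is light.

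Now run the recursion for $w$, scanning rows with Lemma 11. By induction, each scanned range contains the true leftmost minimum of its row. That entry is light, so the scan returns it. Within one level, the scan lengths and distances total $O(\mathrm{span})$.

Finally, apply Lemma 11 to the row minima in order. Their columns are nondecreasing, so their distances also total $O(\mathrm{span})$. ∎

### 5.3 Finding the blocks

The next lemma adapts the doubling-prefix lemma of Gagie, He and Navarro [8, Lemma 2]. The sides of tree edges play the role of labels.

**Lemma 13.** Given a list of $N\le n^{O(1)}$ vertices, possibly with repetitions, we can find $O(\log n)$ *candidate* vertices in $\tilde O(N)$ time with the following property. If a side $Y$ of a tree edge contains more than $1/5$ of the entries of some nonempty prefix, then $Y$ contains a candidate.

*Proof.* For each length $s=\min(2^i,N)$, sort the prefix of length $s$ by preorder. Take every $\lceil s/10\rceil$-th entry, starting with the first. This gives at most ten candidates per length.

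Any prefix is contained in one of these prefixes that is less than twice as long. So for some $s$, the set $Y$ contains more than $s/10$ of the first $s$ entries. These entries are cyclically consecutive in the sorted order, and therefore include a candidate. ∎

**Lemma 14.** In $\tilde O(n)$ time we can find a collection of blocks, each with a *budget* $z\ge1$, such that:

1. the budgets total $\tilde O(n)$, and each block has span $O(z)$;
2. each cut $S_{ef}$ of a block is within distance $z$ of one of $\varnothing$, $S_e$, $S_f$;
3. every tight cut $S_{ef}$ belongs to some block.

*Proof.* A *cluster* is a connected subtree of $T$ with at least one edge and at most two *boundary vertices*. These are its vertices that are incident with a tree edge outside it. Its other vertices are *internal*.

A top tree [1] is a binary hierarchy of clusters of height $O(\log n)$, and can be built in $\tilde O(n)$ time. Its root is $T$ and its leaves are the single edges. Each non-leaf cluster is the edge-disjoint union of its two children, which share one vertex. Writing $|C|$ for the number of vertices of $C$, we have $\sum_C|C|=O(n\log n)$. Each vertex is internal to $O(\log n)$ clusters.

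The *spine* of a single edge is the edge itself. The spine of any other cluster is the path between its two boundary vertices, and is empty if there are fewer than two. We use two immediate facts.

* All vertices of $T$ lying between two spine edges of $C$ belong to $C$.
* If an edge of $C$ is off the spine, one of its sides consists of internal vertices of $C$. All tree edges outside $C$ lie on its other side.

Say that an edge of $H$ *covers* the edges on the $T$-path between its endpoints.

**Construction.** For each non-leaf cluster $C$, create the following blocks, each with budget $|C|$.

*Type I.* Pair the spines of the two children, if both are nonempty. Both spines end at the shared vertex, so they form a block.

*Type II.* Take each child with a nonempty spine $P$, and each end $x$ of $P$. Let $e_x$ be the edge of $P$ at $x$.

* List the edges of $H$ that cover $e_x$ and touch an internal vertex of $C$. Order them by decreasing number of covered edges of $P$.
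* Replace each listed edge by its endpoint on $x$'s side of $e_x$, and apply Lemma 13.
* For each candidate $y$, let $Q_y$ consist of the edges on the path from $x$ to $y$ whose side containing $y$ has at most $|C|$ vertices. If $Q_y$ is nonempty, create the block $(P,Q_y)$.

The lists have total length $O(|E(H)|\log n)$. Coverage is computed with lowest common ancestor queries. Each $Q_y$ is found by walking at most $|C|$ steps from $y$ towards $x$. The construction therefore takes $\tilde O(n)$ time.

**Properties 1 and 2.** Each cluster creates $O(\log n)$ blocks. Each has span $O(|C|)$, by the first fact and the definition of $Q_y$. This proves property 1.

For Type II, we have $d(S_{ef},S_e)\le|Y_f|\le|C|$. For Type I, either both edges lie on the spine of $C$, in which case $d(S_{ef},\varnothing)\le|C|$, or one of them has a side inside $C$. This proves property 2.

**Property 3.** Let $S_{ef}$ be tight, and let $Y$ be the side of $f$ away from $e$. Consider the lowest cluster containing both edges, with children $A\ni e$ and $B\ni f$. If both edges lie on the spines of these children, a Type I block contains the cut.

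Otherwise we claim that, possibly after exchanging $e$ and $f$, some cluster $C$ has a child $A'$ such that:

* $e$ lies on the spine of $A'$, and $f\notin A'$;
* $|Y|\le|C|$;
* every edge of $H$ covering both $e$ and $f$ touches an internal vertex of $C$.

If exactly one of the two edges lies on its child's spine, let it be $e$. Take $A'=A$ and let $C$ be its parent. The set $Y$ consists of internal vertices of $B$, and hence of $C$, so the claim holds.

If neither does, let $C_e\subseteq A$ be the lowest cluster that contains $e$ off its spine. Define $C_f\subseteq B$ likewise, and assume $|C_f|\le|C_e|$. Take $C=C_e$, and let $A'$ be its child containing $e$. By minimality, $e$ lies on the spine of $A'$. Also $Y\subseteq C_f$, and one side of $e$ consists of internal vertices of $C$. The claim holds again.

The tree path from $e$ to $f$ leaves $A'$ through an end $x$ of its spine $P$. Consider the Type II list for $C$, $P$ and $x$. Let $p$ be the number of edges of $H$ that cover both $e$ and $f$. All of them cover $e_x$, so all of them are in the list. Moreover,
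$$5L/4\ge h(S_{ef})=h(S_e)+h(S_f)-2p\ge2L-2p,$$
so $p\ge3L/8$.

The listed edges that cover $e$ form a prefix. Exactly $p$ of them also cover $f$, and the recorded endpoints of these lie in $Y$. The others cross $S_{ef}$, so there are at most $5L/4$ of them. The fraction of the prefix lying in $Y$ is therefore at least
$$\frac{3/8}{3/8+5/4}=\frac3{13}>\frac15.$$
By Lemma 13, some candidate $y$ lies in $Y$. Since $|Y|\le|C|$, we have $f\in Q_y$. ∎

### 5.4 Proof of Theorem 3

Apply Lemma 12 to every block of Lemma 14. This takes $\tilde O(n)$ time and leaves at most one winner per block. It remains to compare the winners with each other and with the cuts $S_e$.

Root $T$ and identify $S_e$ with the subtree below $e$. List these cuts one heavy path at a time, from top to bottom, starting each path with the edge above it if there is one. The subtrees on one path form a chain. Walking from $\varnothing$ through that chain and back has length at most twice the size of its largest member. Each vertex lies below the tops of $O(\log n)$ heavy paths, so the distances in the list total $O(n\log n)$.

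Put $\varnothing$ at the front as a placeholder. Insert each block winner immediately after a nearby entry given by property 2 of Lemma 14. By the triangle inequality, each insertion adds at most twice the block's budget to the total distance.

Remove the placeholder and apply Lemma 11. If any $T$-cut is tight, we obtain in $\tilde O(n)$ time a light cut that is at least as good as every tight $T$-cut.

Repeat this for all $L=\tilde O(1)$ trees. Evaluate each resulting light cut in $\tilde O(n)$ time from the prefix sums, using
$$w(S)=\sum_{v\in S}\big(w(v,V)-w(v,S)\big),$$
and return the best one.

By (P1), a minimum cut of $G$ is a tight $T$-cut for one of the trees. So the returned cut is a minimum cut. The total time is $O(m)+\tilde O(n)$. This proves Theorem 3 and, together with Theorem 2, proves Theorem 1. ∎
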